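\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GMC}{\operatorname{GMC}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}
\title{A universal operator for $\beta$-ensembles and their scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{Naj18}, Najnudel raises the problem of finding a random operator which has the sine process as its spectrum and is related to many random matrix ensembles. We give an exact answer for every $\beta>0$. The operator is the multiplication by $x$ on $L^2(M)$, where $M$ is a multiplicative chaos on the real line. Its compressions to explicit spaces of functions have as spectra the Gaussian, Laguerre and Hua--Pickrell $\beta$-ensembles of every size, as well as the $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ processes. In particular, the Tracy--Widom laws are given by a variational formula in $M$. The starting point is an identity between the circular $\beta$-ensemble and Gaussian multiplicative chaos, proven by Chhaibi and Najnudel \cite{CN19} for $\beta\ge2$. We extend it to $\beta<2$, where, as they predicted, the chaos is replaced by its atomic dual.
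\end{abstract}

\section*{Introduction}

Let $\beta>0$, $n\ge1$, and let $W$ be a nonnegative function on $\R$. The $\beta$-ensemble of size $n$ and weight $W$ is the law of $n$ points with density proportional to
$$\prod_{j<k}|x_j-x_k|^\beta\prod_j W(x_j).$$
A Gaussian weight gives the Gaussian ensembles, and a Gamma density gives the Laguerre (Wishart) ensembles. The weights $(1+x^2)^{-u}e^{v\arctan x}$ give the Hua--Pickrell ensembles, one of which is mapped to the circular ensemble by the Cayley transform. As $n$ grows, the Gaussian ensembles converge to the $\mathrm{Sine}_\beta$ process in the bulk \cite{VV09} and to the $\mathrm{Airy}_\beta$ process at the edge \cite{RRV11}. The first of these is also the limit of the circular ensembles \cite{KS09,Nak14}, and for $\beta=2$ it is the determinantal sine process.

Two approaches realize such limits as spectra. The first one puts the matrices of all sizes on a single probability space. Borodin and Olshanski \cite{BO01}, building on Olshanski and Vershik \cite{OV96}, show that the rescaled eigenvalues of the minors of an infinite Hua--Pickrell matrix converge almost surely. For the corresponding coupling of the Circular Unitary Ensemble, Maples, Najnudel and Nikeghbali \cite{MNN13,MNN18} prove that the eigenvectors converge too, and they build a limiting operator on a space which is not a Hilbert space. Najnudel \cite{Naj18} extends the convergence of eigenvectors to all unitarily invariant infinite matrices. The second approach starts from the sparse matrix models of Dumitriu and Edelman \cite{DE02} and of Killip and Nenciu \cite{K04}. It leads to the stochastic Airy operator \cite{RRV11} and to the Dirac operator of Valk\'o and Vir\'ag \cite{VV17}. Each of these operators is attached to a particular family of models. This limitation is pointed out in the introduction of \cite{Naj18}, together with the problem of finding a more universal operator.

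The answer given here can be read as a positive temperature version of a theorem of Stieltjes. If $w$ is a classical weight, the zeros of the $n$-th orthogonal polynomial of $w(x)\,dx$ maximize $\prod_{j<k}|x_j-x_k|^2\prod_j\sigma(x_j)w(x_j)$, where $\sigma$ is a polynomial of degree at most two \cite[Section 6.7]{Sze75}. We replace $dx$ by a random measure $M$ which depends on $\beta$, but on neither $w$ nor $n$. We prove that the density of the zeros is then proportional to the power $\beta/2$ of the same expression, for the Hermite, Laguerre and Hua--Pickrell weights. These zeros are the eigenvalues of a compression of the multiplication by $x$ on $L^2(M)$. Since $M$ is invariant in law under affine maps, up to a constant factor, the scaling limits can be taken inside this one Hilbert space. The $\mathrm{Sine}_\beta$ process then comes from band-limited functions, and the $\mathrm{Airy}_\beta$ process from the Airy transforms of functions on the half-line.

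The closest earlier result, on which we rely, is due to Chhaibi and Najnudel \cite{CN19}. For $\beta\ge2$, they show that the projective limit of the circular $\beta$-ensembles is the Gaussian multiplicative chaos on the circle. They leave open the case $\beta<2$, which contains the orthogonal ensemble, and predict a link with the atomic chaos of Barral, Jin, Rhodes and Vargas \cite{BJRV13}. We prove that the two measures are equal in law after normalization. For the Gaussian ensembles, Breuer, Forrester and Smilansky \cite{BFS07} found the spectral type of the infinite tridiagonal model. Our results give the law of its spectral measure.

\section{Multiplicative chaos and statement of the main results}

We fix $\beta>0$ and set
$$a=\beta/2,\qquad \gamma=\sqrt{2/\beta},\qquad q=1+\gamma^2.$$
We write $\T$ for the unit circle, $\ell$ for its uniform probability measure, and $\jb z=1+|z|$. For independent standard complex Gaussian variables $\mathcal N_k$, the field
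$$G(z)=2\re\sum_{k\ge1}\mathcal N_k\frac{z^k}{\sqrt k},\qquad |z|<1,$$
has covariance $-2\log|1-z\bar w|$. For $0<\kappa<1$, its Gaussian multiplicative chaos is
$$\GMC^\kappa(G)=\lim_{r\to1}(1-r^2)^{\kappa^2}e^{\kappa G(r\zeta)}\ell(d\zeta),$$
and the critical chaos is $\GMC^1(G)=\lim_{\kappa\uparrow1}\GMC^\kappa(G)/(1-\kappa)$. Both limits hold in probability \cite{RV14,APS19}. We define a random measure $\tilde\mu$ on $\T$ as follows.
\begin{itemize}
\item If $\beta\ge2$, then $\tilde\mu=\GMC^\gamma(G)$.
\item If $\beta<2$, let $\rho=\GMC^{1/\gamma}(G)$. Then $\tilde\mu=\sum_ku_k\delta_{\zeta_k}$, where, given $G$, the points $(\zeta_k,u_k)$ form a Poisson process of intensity $\rho(d\zeta)\,u^{-1-a}du$ on $\T\times(0,\infty)$. This is the dual chaos of \cite{BJRV13}. We call it the $a$-stable noise of intensity $\rho$.
\end{itemize}
Multiplying the intensity of an $a$-stable noise by $e^{ah}$ amounts, in law, to multiplying the noise by $e^h$. In both cases, therefore, adding to $\gamma G$ a harmonic function $h$ which is smooth up to the boundary multiplies $\tilde\mu$ by $e^h$.

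We identify $\R$ with $\T\setminus\{1\}$ by $\zeta=(x-i)/(x+i)$, and we set
$$M(dx)=(1+x^2)^q\,\tilde\mu(d\zeta).$$
For $\beta\ge2$, this is the chaos $e^{\gamma h(x)}dx$ of the Gaussian field $h$ on $\R$ with covariance $-2\log|x-y|$, defined up to an additive constant. Our operator is
$$(XF)(x)=xF(x),\qquad F\in L^2(M).$$
The \emph{compression} of $X$ to a finite-dimensional space $V$ is the self-adjoint operator on $V$ with quadratic form $\int x|F|^2dM$.

We now recall what is known for the circular ensemble, with the notation of \cite{Sim05}. The monic orthogonal polynomials $\Phi_k$ of a probability measure on $\T$, and their reverses $\Phi_k^*(z)=z^k\overline{\Phi_k(1/\bar z)}$, satisfy
\begin{equation}\label{szego}
\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*,\qquad \Phi_{k+1}^*=\Phi_k^*-\alpha_kz\Phi_k,
\end{equation}
and the Verblunsky coefficients $\alpha_k$ determine the measure. Let $\eta,\alpha_0,\alpha_1,\dots$ be independent and rotation invariant, with $|\eta|=1$ and $|\alpha_k|^2$ of law $\mathrm{Beta}(1,a(k+1))$. Let $\mu$ be the measure with coefficients $(\alpha_k)_{k\ge0}$. Let $\mu_N$ be the measure with coefficients $(\alpha_0,\dots,\alpha_{N-2},\eta)$. Its atoms $z_1,\dots,z_N$ are the zeros of
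$$X_N(z)=\Phi^*_{N-1}(z)-\eta z\Phi_{N-1}(z)=\prod_j(1-z\bar z_j).$$
Throughout the paper, $g_1,g_2,\dots$ are independent Gamma variables of parameter $a$.

\begin{proposition}[\cite{K04,CN19}]\label{known}
\begin{enumerate}
\item[(i)] The points $z_j$ have density proportional to $\prod_{j<k}|z_j-z_k|^\beta$. The masses $\pi_j=\mu_N(\{z_j\})$ are proportional to $g_j^{-1}|X_N'(z_j)|^{-2}$, where $(g_j)$ is independent of $(z_j)$.
\item[(ii)] Almost surely, $\Phi_N^*$ converges locally uniformly in the unit disc to a function $\Phi_\infty^*$ without zeros, and $-2\log|\Phi^*_\infty|=\gamma G$ for a field $G$ distributed as above.
\item[(iii)] If $\beta\ge2$ and $\tilde\mu$ is built from this field, then $\mu=\tilde\mu/\tilde\mu(\T)$.
\end{enumerate}
\end{proposition}

\begin{remark}
Killip and Nenciu show that the measure with the reversed coefficients $(-\eta\bar\alpha_{N-2},\dots,-\eta\bar\alpha_0,\eta)$ has Dirichlet masses $\tilde\pi_j$, independent of its atoms. These atoms are again the $z_j$, and $\tilde\pi_j=|\Phi_{N-1}(z_j)/X_N'(z_j)|$. By the Christoffel--Darboux formula, $\pi_j\tilde\pi_j|X_N'(z_j)|^2$ does not depend on $j$, which gives (i). Part (ii) is \cite[Proposition 3.1]{CN19}. Together with \eqref{szego} and $\alpha_N\to0$, it implies that $\Phi_N\to0$ and $X_N\to\Phi^*_\infty$ in the disc.

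Theorem 2.1 of \cite{CN19} is stated as an identity in law, and (iii) is what its proof gives. One can also recover (iii) from the statement. Write $\mu$ as the normalized chaos of a field $G'$. For $|w|<1$, adding $\gamma^{-1}\log|1-\bar wz|^2$ to $G'$ multiplies $\mu$ by $|1-\bar w\zeta|^2$. By Christoffel's formula and $\Phi_N\to0$, this divides $\Phi_\infty^*$ by $1-\bar wz$, and so adds the same function to $G$. These functions generate a dense subgroup of the Cameron--Martin space. Hence $G-G'$ is deterministic, and therefore zero.
\end{remark}

Our first result removes the restriction on $\beta$.

\begin{theorem}\label{dual}
For $\beta<2$, conditionally on the field $G$ of Proposition \ref{known}(ii), the measure $\mu$ has the law of $\tilde\mu/\tilde\mu(\T)$.
\end{theorem}

The normalized jumps of a stable noise follow a Poisson--Dirichlet law \cite{PY97}. We thus obtain an exact duality between $\beta$ and $4/\beta$. For $\beta<2$, the masses of $\mu$ have law $\mathrm{PD}(\beta/2,0)$, and its atoms are independent samples from the measure $\mu$ of parameter $4/\beta$.

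The main result is that the same measure $M$ produces the other ensembles.

\begin{theorem}\label{finite}
Let $\beta>0$ and $n\ge1$, and let $(w,\sigma)$ be one of the following pairs:
$$\begin{array}{lll}
w=e^{-x^2/2},&\sigma=1;&\\[2pt]
w=x^pe^{-x}\mathbf 1_{x>0},&\sigma=x,&p>-1-2/\beta;\\[2pt]
w=(1+x^2)^{-s}e^{2t\arctan x},&\sigma=1+x^2,& s>n+1/\beta,\ t\in\R.
\end{array}$$
Then $\int\jb x^{2n-1}w\,dM<\infty$ almost surely. The eigenvalues $x_1,\dots,x_n$ of the compression of $X$ to $\{\sqrt w\,P:\deg P<n\}$ have density proportional to
\begin{equation}\label{density}
\prod_{j<k}|x_j-x_k|^\beta\prod_j\big(\sigma(x_j)w(x_j)\big)^{\beta/2}.
\end{equation}
In the basis given by the orthonormal polynomials of $wM$, the squared last coordinates of the unit eigenvectors are proportional to $\sigma(x_j)g_j$, where $(g_j)$ is independent of $(x_j)$.
\end{theorem}

The conditions on $p$ and $s$ are exactly those under which \eqref{density} is integrable. The choice $s=n+2/\beta$, $t=0$ gives the Cayley transform of the circular ensemble. For $\beta=2$, the choice $s=n+1+\re s'$, $t=\im s'$ gives the spectrum of the $n\times n$ minor under the Hua--Pickrell measure of parameter $s'$, for every $s'$ with $\re s'>-1/2$. Here is a first consequence.

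\begin{proposition}
Let $J$ be the infinite symmetric tridiagonal matrix with independent entries $J_{k,k}\sim N(0,2/\beta)$ and $J_{k,k+1}\sim\chi_{\beta k}/\sqrt\beta$, for $k\ge1$. Its spectral measure at the first basis vector has the law of $e^{-x^2/2}M(dx)$, divided by its total mass. In particular, $J$ and $X$ can be coupled so as to be unitarily equivalent.
\end{proposition}

\begin{proof}
A finite Jacobi matrix is determined by its eigenvalues and the last coordinates of its eigenvectors. By Theorem \ref{finite} and \cite{DE02}, the $n\times n$ minors of $J$ and of the Jacobi matrix of $e^{-x^2/2}M$ therefore have the same law for every $n$. The measure $e^{-x^2/2}M$ has Gaussian tails, so its moment problem is determinate.
\end{proof}

We turn to infinite-dimensional subspaces. We normalize $\mathrm{Sine}_\beta$ to have intensity one. Let $\mathcal S$ be the space of Schwartz functions $F$ such that $\int F(x)e^{-i\xi x}dx$ has compact support in $(-\pi,\pi)$, and let $\mathcal B$ be the closure of $\mathcal S$ in $L^2(M)$.

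\begin{theorem}\label{sine}
Almost surely, $\mathcal B$ is a Hilbert space of entire functions with a reproducing kernel $K$. For $\xi\in\R$, let $\Lambda(\xi)$ consist of $\xi$ and the zeros of $K(\cdot,\xi)$. The restriction of $X$ to $\mathcal S$ has a self-adjoint extension in $\mathcal B$ with simple spectrum $\Lambda(\xi)$ and eigenvectors $K(\cdot,\lambda)$, $\lambda\in\Lambda(\xi)$.

The set $\Lambda(0)$ has the Palm distribution of $\mathrm{Sine}_\beta$. For a suitable random $\xi$, defined on an extension of the probability space, $\Lambda(\xi)$ is a $\mathrm{Sine}_\beta$ process.
\end{theorem}

For a Schwartz function $g$, let $F_g(x)=\int g(t)\Ai(x+t)\,dt$. Let $\mathcal D$ be the space of all $F_g$ with $g$ smooth and compactly supported in $(0,\infty)$. The Airy equation shows that $X$ maps $\mathcal D$ into itself.

\begin{theorem}\label{airy}
Almost surely, the restriction of $X$ to $\mathcal D$ is bounded above, and its Friedrichs extension in the closure of $\mathcal D$ has discrete spectrum. This spectrum is an $\mathrm{Airy}_\beta$ process. In particular,
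$$\sup_{F\in\mathcal D\setminus\{0\}}\frac{\int x|F(x)|^2M(dx)}{\int|F(x)|^2M(dx)}$$
has the Tracy--Widom law of parameter $\beta$, normalized as in \cite{RRV11}.
\end{theorem}

\begin{remark}
The proofs of the last two theorems give almost sure limits of eigenvalues, as in \cite{MNN18,Naj18}, for a coupling which is different from the one used there. Universality is meant here in the sense of exact identities: nothing is claimed about general Wigner matrices. We expect Theorem \ref{finite} to hold for the Jacobi weights too, but our proof does not cover them.
\end{remark}

Below, $C$ denotes constants which may change from line to line. From Section \ref{secbounds} on, they may depend on the realization of $M$.

\section{Proof of Theorem \ref{dual}}

In this section $a<1$. The variables $1/g_j$ then lie in the domain of attraction of an $a$-stable law. Proposition \ref{known}(i) suggests that $\mu_N$ is close to a stable noise of intensity
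$$\rho_N=\frac1{c_N}\sum_j|X_N'(z_j)|^{-\beta}\delta_{z_j}.$$
We choose $c_N=NZ_{N-1}/Z_N$, where $Z_N=\Gamma(1+aN)/\Gamma(1+a)^N$ is the partition function of the circular ensemble. Thus $c_N\sim CN^{1-a}$. We set
$$Y_N=-\beta\log|X_N|,\qquad Y=-\beta\log|\Phi_\infty^*|=G/\gamma,\qquad L_x(z)=-\beta\log|1-z\bar x|.$$
The function $L_x$ is the covariance of $Y$ with its boundary value at $x\in\T$.

The factor $|X_N'(z_j)|^{-\beta}$ cancels exactly the interaction of $z_j$ with the other points. Hence, for every measurable $H\ge0$,
\begin{equation}\label{removal}
\E\int H(x,Y_N,\rho_N)\,\rho_N(dx)=\int\E\,H(x,Y_{N-1}+L_x,\rho^x_{N-1})\,\ell(dx),
\end{equation}
where
$$\rho^x_{N-1}(dy)=\frac{|X_{N-1}(x)|^{-\beta}}{c_N}\,\delta_x(dy)+\frac{c_{N-1}}{c_N}\,|x-y|^{-\beta}\rho_{N-1}(dy).$$

\medskip\noindent\emph{Moments of $X_N$.} We claim that
\begin{align}
\E|X_N(z)|^t&\le C_t(1-|z|)^{-t^2/(2\beta)},&&|z|<1,\ t>-1,\label{mom1}\\
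\E|X_N(z)|^{-t}&\le CN^{Ct^2},&&|z|=1,\ 0<t\le1/2.\label{mom2}
\end{align}
Let $b_k=\Phi_k/\Phi_k^*$, so that $|b_k|\le1$ on the closed disc and
\begin{equation}\label{product}
\Phi^*_{k+1}=\Phi_k^*(1-\alpha_kzb_k),\qquad X_N=\Phi_{N-1}^*(1-\eta zb_{N-1}).
\end{equation}
Averaging over $\eta$ reduces both bounds to the same bounds for $\Phi_{N-1}^*$. For $0<t\le1/2$ and $|u|\le1$, the average of $|1-e^{i\theta}u|^{-t}$ over $\theta$ is at most $1+Ct^2|u|^2$. Since $\E|\alpha_k|^2\le C/(k+1)$, this gives \eqref{mom2}.

For $|z|<1$, the sequence $\log|\Phi_k^*(z)|$ is a martingale. The identity
$$1-|b_{k+1}|^2=\frac{(1-|\alpha_k|^2)(1-|zb_k|^2)}{|1-\alpha_kzb_k|^2}$$
gives $\E|b_{k+1}|^2\le\E|\alpha_k|^2+|z|^2\E|b_k|^2$. Hence $\E|b_k(z)|^2=O(1/k)$, and the martingale is bounded in $L^2$. Its limit is Gaussian with variance $-\beta^{-1}\log(1-|z|^2)$, so \eqref{mom1} follows from Jensen's inequality.

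\medskip\noindent\emph{Uniform integrability.} Let $B(x,r)=\{y\in\T:|y-x|<r\}$. For $r<1$ and $z=(1-r)x$, \eqref{removal} and \eqref{mom1} give
$$\E\big[\rho_N(B(x,r))e^{-Y_N(z)}\big]=\E|X_{N-1}(z)|^\beta\int_{B(x,r)}|1-z\bar y|^\beta\ell(dy)\le Cr^{1+a}.$$
For small $\epsilon>0$, H\"older's inequality and \eqref{mom1} then yield
$$\E\,\rho_N(B(x,r))^\epsilon\le(Cr^{1+a})^\epsilon\big(\E e^{\epsilon Y_N(z)/(1-\epsilon)}\big)^{1-\epsilon}\le Cr^{\epsilon(1+a)-C\epsilon^2}.$$
The bound remains true for $1\le r\le3$, because $\E\rho_N(\T)=1$. We fix $\epsilon$ so small that $\theta=\epsilon(1-a)-C\epsilon^2$ is positive. Summing over dyadic distances from $x$, and using the subadditivity of $u\mapsto u^\epsilon$, we get
$$\E\Big(\int_{B(x,r)}|x-y|^{-\beta}\rho_N(dy)\Big)^\epsilon\le Cr^\theta.$$
By \eqref{mom2}, the $\epsilon$-th moment of the atom of $\rho^x_{N-1}$ at $x$ is at most $CN^{-\theta}$. We deduce from \eqref{removal} that
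\begin{equation}\label{ui}
\E\int\rho_N(B(x,r))^\epsilon\rho_N(dx)\le C(r^\theta+N^{-\theta}),\qquad0<r\le3.
\end{equation}
With $r=3$, we see that $\rho_N(\T)$ is bounded in $L^{1+\epsilon}$. Let $(Y,\rho_\infty)$ be a subsequential limit in law of $(Y_N,\rho_N)$. Letting $N\to\infty$ and then $r\to0$ in \eqref{ui} shows that $\rho_\infty$ has no atoms.

\medskip\noindent\emph{Identification of the limit.} Let $\rho=\GMC^{1/\gamma}(G)$. Let $H\ge0$ be a bounded continuous function of the field, and let $f\ge0$ be continuous on $\T$. By \eqref{removal} and uniform integrability,
$$\E[H(Y)\rho_\infty(f)]=\int f(x)\,\E H(Y+L_x)\,\ell(dx)=\E[H(Y)\rho(f)].$$
The second equality is Girsanov's formula for the subcritical chaos \cite{RV14,Sha16}. Hence $\E[\rho_\infty(f)\mid Y]=\rho(f)$.

Now let $k\ge0$ be continuous on $\T^2$ and zero near the diagonal. We apply \eqref{removal} twice, then Fatou's lemma, and then Girsanov's formula twice. This gives
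\begin{align*}
\E[H(Y)\,\rho_\infty^{\otimes2}(k)]&\le\iint\frac{k(x,y)}{|x-y|^\beta}\,\E H(Y+L_x+L_y)\,\ell(dx)\ell(dy)\\
&=\E[H(Y)\,\rho^{\otimes2}(k)].
\end{align*}
Let $k$ increase to $f\otimes f$ off the diagonal. As $\rho_\infty$ has no atoms, we obtain $\E[\rho_\infty(f)^2\mid Y]\le\rho(f)^2$. The conditional variance of $\rho_\infty(f)$ is thus zero, and $\rho_\infty=\rho$. We have proven that $(Y_N,\rho_N)$ converges in law to $(Y,\rho)$.

\medskip\noindent\emph{The stable limit.} Let $m_j=\rho_N(\{z_j\})$. By Proposition \ref{known}(i), $\mu_N$ is proportional to $\nu_N=\sum_jm_j^{1/a}g_j^{-1}\delta_{z_j}$. As $u\to0$, we have
$$-\log\E e^{-u/g_1}\sim cu^a,\qquad c=\Gamma(1-a)/\Gamma(1+a).$$
Moreover, $\max_jm_j\to0$ in probability, since $\rho$ has no atoms. Therefore
$$\E\big[H(Y_N)e^{-\nu_N(f)}\big]\longrightarrow\E\big[H(Y)e^{-c\rho(f^a)}\big].$$
This says that $(Y_N,\nu_N)$ converges in law to $(Y,c'\tilde\mu)$ for a constant $c'>0$. On the other hand, $(Y_N,\mu_N)$ converges almost surely to $(Y,\mu)$. Dividing by the total masses completes the proof. \qed

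\section{Preliminary invariance and bounds}\label{secbounds}

From now on $\beta>0$ is arbitrary, and we take $\mu=\tilde\mu/\tilde\mu(\T)$. For a bijection $\psi$, we write $\psi^*\nu$ for the measure $B\mapsto\nu(\psi(B))$. The next facts are standard, and we include a short proof.

\begin{proposition}\label{bounds}
\begin{enumerate}
\item[(i)] For every real M\"obius map $\varphi$, the measures $\varphi^*M$ and $|\varphi'|^qM$ have the same law up to a random constant factor.
\item[(ii)] Almost surely, $\int|1-\zeta|^{-u}\mu(d\zeta)<\infty$ for all $u<q$.
\item[(iii)] There is a deterministic $A$ such that almost surely
$$M([-R,R])\le CR^A,\qquad M(I)\ge C^{-1}|I|^A\jb x^{-A},$$
for all $R\ge1$, all intervals $I$ of length at most $1$, and all $x\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi$ be a conformal or anticonformal automorphism of the disc. The field $G'=G\circ\psi-G(\psi(0))$ has the same law as $G$. For $\kappa<1$, consider the measure $e^{-\kappa G(\psi(0))}\psi^*\GMC^\kappa(G)$. It is a function of $G'$, it is multiplied by $e^{\kappa h}$ when $h$ is added to $G'$, and by Girsanov's formula its expectation is $|\psi'|^{1+\kappa^2}\ell$. By Shamov's characterization \cite{Sha16}, it equals $|\psi'|^{1+\kappa^2}\GMC^\kappa(G')$. This identity passes to the limit $\kappa\to1$. For $\beta<2$, we take $\kappa=1/\gamma$ and raise the factors to the power $1/a$. In all cases,
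\begin{equation}\label{cov}
\psi^*\tilde\mu=e^{\gamma G(\psi(0))}|\psi'|^q\,\tilde\mu',
\end{equation}
where $\tilde\mu'$ has the law of $\tilde\mu$. The derivative of the Cayley map has modulus $2/(1+x^2)$, so the chain rule gives (i).

Let $I$ be an arc of small length $r$ and center $\zeta$, and choose $\psi$ with $\psi(0)=(1-r)\zeta$. The arc $\psi^{-1}(I)$ has length bounded below, and $|\psi'|$ is of order $r$ on it. By \eqref{cov}, $\tilde\mu(I)$ is comparable to
$$r^q\,e^{\gamma G((1-r)\zeta)}\,\tilde\mu'(\psi^{-1}(I)).$$
Here $G((1-r)\zeta)$ is Gaussian with variance $2\log(1/r)+O(1)$. The mass of a fixed arc has finite moments of some positive order and of some negative order. This is in \cite{RV14} for $\beta>2$ and in \cite{DRSV14,Pow21} for $\beta=2$. For $\beta<2$, this mass is the product of a power of a subcritical mass and an independent stable variable.

We apply the Borel--Cantelli lemma twice. Along dyadic arcs centered at $1$, it gives $\tilde\mu(I)\le C_\epsilon|I|^{q-\epsilon}$ for every $\epsilon>0$, which proves (ii). Along all dyadic arcs, it gives $\tilde\mu(I)\ge C^{-1}|I|^{A}$ for $A$ large. After increasing $A$, this proves the lower bound in (iii). The upper bound is clear from the definition of $M$.
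\end{proof}

\section{Proof of Theorem \ref{finite}}

The eigenvalues of the compression are the zeros $x_j$ of the $n$-th orthogonal polynomial $P_n$ of $wM$. They are the nodes of the Gauss quadrature
$$\int R\,w\,dM=\sum_j\lambda_jR(x_j),\qquad\deg R\le2n-1.$$
By the Christoffel--Darboux formula, the squared last coordinates of the eigenvectors are proportional to $\lambda_j^{-1}P_n'(x_j)^{-2}$. We must therefore prove \eqref{density} and
\begin{equation}\label{weights}
\lambda_j\ \text{ is proportional to }\ \big(\sigma(x_j)\,g_j\,P_n'(x_j)^2\big)^{-1}.
\end{equation}
Neither statement is affected by multiplying $w$, $\sigma$ or $M$ by a constant.

\subsection*{The Hua--Pickrell weights}

Let $d=s-n-\gamma^2-it$, so that $\re d>-1/\beta$. Let $\omega(\zeta)=|(1-\zeta)^d|^2$. Since $1-\zeta=2i/(x+i)$, the measure $\omega\mu$ is proportional to $(1+x^2)^{n-1}wM$. As $1-2\re d<q$, Proposition \ref{bounds}(ii) gives
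\begin{equation}\label{integrable}
\int|1-\zeta|^{-1}\omega\,d\mu<\infty,
\end{equation}
which is the required finiteness of $\int\jb x^{2n-1}w\,dM$.

Write a polynomial of degree at most $n$ as $Q(\zeta)=P(x)/(x+i)^n$. The equations
\begin{equation}\label{orth}
\int\overline{Q(\zeta)}\,\frac{\zeta^k}{\zeta-1}\,\omega\,d\mu=0,\qquad1\le k\le n,
\end{equation}
say that $P$ is orthogonal in $L^2(wM)$ to all polynomials of degree less than $n$. Their solutions thus form a line. A nonzero solution has $n$ zeros $z_j\in\T\setminus\{1\}$, which are the images of the $x_j$.

We find the law of these zeros by a change of measure. A similar change of measure appears in the matrix models of Bourgade, Nikeghbali and Rouault \cite{BNR09}. For $r<1$, let
$$\omega_r(\zeta)=|(1-r\zeta)^d|^2,\qquad\delta=a\bar d.$$
Weight the law of $(\alpha_k)$ by $|\Phi_\infty^*(r)^\delta|^2$. Since $\log\Phi_\infty^*(z)=-\gamma\sum_k\mathcal N_kz^k/\sqrt k$, this adds $\log\omega_r$ to $\gamma G$. It does not change the conditional law of $\mu$ given $G$. By Proposition \ref{known}(iii) and Theorem \ref{dual}, we obtain:
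\begin{equation}\label{tilt}
\begin{gathered}
\text{the Verblunsky coefficients of }\omega_r\mu\text{ have the law}\\
\text{of }(\alpha_k)\text{ weighted by }|\Phi_\infty^*(r)^\delta|^2.
\end{gathered}
\end{equation}

We need two identities. Let $f_k$ be the Schur function with parameters $\alpha_k,\alpha_{k+1},\dots$, so that $|f_k|<1$ in the disc and
\begin{equation}\label{schur}
f_k=\frac{\alpha_k+zf_{k+1}}{1+\bar\alpha_kzf_{k+1}}.
\end{equation}
Put $f=f_{n-1}(r)$. The first identity is
\begin{equation}\label{factor}
\Phi_\infty^*(r)=U\,\Phi_{n-1}^*(r)\big(1-rb_{n-1}(r)f\big).
\end{equation}
Here $U$ depends only on $(\alpha_k)_{k\ge n-1}$. When these coefficients are multiplied by a common factor of modulus one, $\log U$ is unchanged, and $f$ is multiplied by this factor. Indeed, \eqref{szego} and \eqref{schur} give
$$\Phi^*_{k+1}-z\Phi_{k+1}f_{k+1}=(1+\bar\alpha_kzf_{k+1})(\Phi_k^*-z\Phi_kf_k),$$
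and the left-hand side tends to $\Phi_\infty^*$. Hence $\log U=\sum_{k\ge n-1}\log(1+\bar\alpha_krf_{k+1}(r))$.

The second identity holds for any measure $\nu$ on $\T$ with infinite support, if $\Phi_{n-1}$ and $f$ are computed from $\nu$. It says that $Q=\zeta\Phi_{n-1}-\bar f\,\Phi_{n-1}^*$ satisfies
\begin{equation}\label{orthr}
\int\overline{Q(\zeta)}\,\frac{\zeta^k}{\zeta-r}\,d\nu=0,\qquad1\le k\le n.
\end{equation}
To see this, let
$$u_k=\int\frac{\overline{\Phi_k}}{\zeta-r}\,d\nu,\qquad v_k=\int\frac{\zeta\,\overline{\Phi_k^*}}{\zeta-r}\,d\nu.$$
Geronimus' theorem \cite{Sim05} states that $u_0=f_0(r)v_0$. By \eqref{szego}, we have $ru_{k+1}=u_k-\alpha_kv_k$ and $v_{k+1}=v_k-\bar\alpha_ku_k$. By induction, $u_k=f_k(r)v_k$, which gives \eqref{orthr} for $k=1$. The other cases follow because $\zeta\Phi_{n-1}$ and $\Phi_{n-1}^*$ are both orthogonal to $\zeta,\dots,\zeta^{n-1}$.

Let $(\alpha_0^{r},\dots,\alpha_{n-2}^{r},f^{r})$ be the quantities associated with $\nu=\omega_r\mu$, and let $r\to1$. We have $|1-r\zeta|=|\zeta-r|\ge|1-\zeta|/2$, so \eqref{integrable} allows us to use dominated convergence. The $\alpha_k^r$ converge almost surely to the coefficients $\alpha_k'$ of $\omega\mu$. By \eqref{orthr}, every limit point $\eta'$ of $f^r$ gives a monic solution $Q$ of \eqref{orth}. This solution is unique and has its zeros on $\T$. Hence $f^r\to\eta'$ almost surely, with $|\eta'|=|Q(0)|=1$. The measure with coefficients $(\alpha_0',\dots,\alpha'_{n-2},\eta')$ has the $z_j$ as its atoms.

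We now compute the law of these coefficients. Before the change of measure, $(U,f)$ is independent of $\alpha_0,\dots,\alpha_{n-2}$, and the argument of $f$ is uniform and independent of $(\log U,|f|)$. We condition on $|f^r|=\varrho$ and use \eqref{tilt} and \eqref{factor}. The conditional law of $(\alpha_0^{r},\dots,\alpha_{n-2}^{r},f^r/\varrho)$ is that of $(\alpha_0,\dots,\alpha_{n-2},\eta)$ weighted by
$$D_{r,\varrho}=\Big|\Big(\Phi_{n-1}^*(r)\big(1-\eta\varrho rb_{n-1}(r)\big)\Big)^\delta\Big|^2.$$
By \eqref{product}, this is a product of $n$ factors $|(1-u)^\delta|^2$. In each of them, $|u|\le1$ and $u$ is rotation invariant given the previous coefficients. As $2\re\delta>-1$, the variables $D_{r,\varrho}$ are bounded in $L^{1+\epsilon}$ for some $\epsilon>0$. When $(r,\varrho)\to(1,1)$, they therefore converge in $L^1$ to
$$|X_n(1)^\delta|^2=\prod_j\omega(z_j)^a.$$
Since $|f^r|\to1$, we conclude that the measure $\sum_j\pi_j\delta_{z_j}$ with coefficients $(\alpha_0',\dots,\alpha_{n-2}',\eta')$ has the law of $\mu_n$ weighted by $\prod_j\omega(z_j)^a$. Thus the zeros of \eqref{orth} have density proportional to
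\begin{equation}\label{circjac}
\prod_{j<k}|z_j-z_k|^\beta\prod_j\omega(z_j)^{\beta/2},
\end{equation}
and the $\pi_j$ are still proportional to $g_j^{-1}|X_n'(z_j)|^{-2}$.

It remains to go back to the line. We have
$$|z_j-z_k|^2=\frac{4(x_j-x_k)^2}{(1+x_j^2)(1+x_k^2)},\qquad\ell(d\zeta)=\frac{dx}{\pi(1+x^2)},$$
and these formulas turn \eqref{circjac} into \eqref{density}. The measure $\sum_j\pi_j\delta_{z_j}$ has the same moments as the normalized measure $\omega\mu$ up to order $n-1$. Hence $\lambda_j$ is proportional to $\pi_j(1+x_j^2)^{-(n-1)}$. Finally, $|X_n'(z_j)|^2$ is proportional to $P_n'(x_j)^2(1+x_j^2)^{-(n-2)}$. This gives \eqref{weights}.

\subsection*{The Hermite and Laguerre weights}

By Proposition \ref{bounds}(i), the result just proven remains true after a dilation of $w$ and $\sigma$. It holds in particular for
$$w=(1+x^2/2s)^{-s},\qquad\sigma=1+x^2/2s.$$
As $s\to\infty$, the moments of $wM$ and the density \eqref{density} converge by dominated convergence. The Gauss quadrature is a continuous function of the moments, so we obtain the Hermite case.

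For the Laguerre case, fix $s>n+1/\beta$. The result holds for $\sigma_\epsilon=x^2+\epsilon^2$ and
$$w_\epsilon=(x^2+\epsilon^2)^{-s}\exp\big(\epsilon^{-1}(\arctan(x/\epsilon)-\pi/2)\big),\qquad 0<\epsilon\le1.$$
The exponential factor is at most $e^{-\pi/(4x)}$ for $x\ge\epsilon$, and at most $e^{-\pi/(4\epsilon)}$ otherwise. Hence $w_\epsilon\le C(1+x^2)^{-s}$ and $\sigma_\epsilon w_\epsilon\le C(1+x^2)^{1-s}$. Letting $\epsilon\to0$ proves \eqref{density} and \eqref{weights} for
$$w=x^{-2s}e^{-1/x}\mathbf 1_{x>0},\qquad\sigma=x^2.$$

Now put $y=1/x$. The points $y_j=1/x_j$ and the weights $\lambda_jx_j^{2n-1}$ form the Gauss quadrature of the image of $x^{2n-1}wM$. By Proposition \ref{bounds}(i), this image has, up to a constant factor, the law of
$$y^pe^{-y}\mathbf 1_{y>0}\,M(dy),\qquad p=2s-2n+1-2q.$$
The condition $s>n+1/\beta$ is equivalent to $p>-1-2/\beta$. Changing variables in \eqref{density} gives the weight $y^{\beta(s-n)-2}e^{-\beta y/2}=(y^{p+1}e^{-y})^{\beta/2}$. Moreover, $\prod_{k\ne j}(y_j-y_k)^2$ is proportional to $P_n'(x_j)^2x_j^{-2(n-2)}$, which gives \eqref{weights} with $\sigma(y)=y$. \qed

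\section{Proof of Theorem \ref{sine}}

We fix an even function $\chi$ with $\chi(0)=1$, whose Fourier transform is smooth and supported in $[-1,1]$. It is entire, and $|\chi(z)|\le C_j\jb z^{-j}e^{|\im z|}$ for all $j$.

For odd $n$, let $R_n=n/\pi$. Let $M_n$ be the image of $(1+x^2/R_n^2)^{-q}M(dx)$ under the map $y=R_n\arctan(x/R_n)$. It is a measure on $(-n/2,n/2)$. By Proposition \ref{bounds}(i), its image under $y\mapsto-e^{2i\pi y/n}$ has the law of $\mu$, after normalization.

Let $\mathcal T_n\subset L^2(M_n)$ be spanned by the functions $e^{2i\pi ky/n}$, $|k|<n/2$, and let $K_n$ be its reproducing kernel. Completing the first $n-1$ Verblunsky coefficients by a number $\eta$ of modulus one gives a quadrature with $n$ nodes, which is exact for $|F|^2$ when $F\in\mathcal T_n$. Every point $\xi$ is a node for a unique $\eta$. If $\Lambda_n(\xi)$ is the corresponding set of nodes, then
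\begin{equation}\label{quad}
\begin{gathered}
K_n(\lambda,\lambda')=0\quad\text{for distinct }\lambda,\lambda'\in\Lambda_n(\xi),\\
\int|F|^2dM_n=\sum_{\lambda\in\Lambda_n(\xi)}\frac{|F(\lambda)|^2}{K_n(\lambda,\lambda)}\quad\text{for }F\in\mathcal T_n.
\end{gathered}
\end{equation}
In particular, the nodes other than $\xi$ are all the zeros of $K_n(\cdot,\xi)$ modulo $n$. We will show that $K_n$ converges, by comparing extremal problems as in \cite{Lub09}.

\medskip\noindent\emph{Growth bounds.} The measures $M_n$ converge vaguely to $M$. There is $A'$ such that, uniformly in $n$,
\begin{equation}\label{Mn}
M_n([-R,R])\le CR^{A'},\qquad M_n(I)\ge C_\delta^{-1}\jb y^{-A'},
\end{equation}
for $R\ge1$ and for all intervals $I\subset[-n/2,n/2]$ of length $\delta\le1$ containing $y$. For $R\le n/4$ and $|y|\le n/4$, this is Proposition \ref{bounds}(iii). For larger $R$, we use that the total mass of $M_n$ is at most $Cn^{2q}$. For larger $|y|$, we use that the middle third of $I$ corresponds to $|x|\le Cn^2/\delta$.

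Let $B\ge A'/2$, let $F\in\mathcal T_n$, and let $m=\sup_\R|F|/\jb y^B$. By periodicity, the supremum is attained at some $y_0\in[-n/2,n/2]$. The function $F$ is its own convolution with a fixed Schwartz function, so $|F'(y)|\le Cm\jb y^B$. Hence $|F|\ge m\jb{y_0}^B/2$ on an interval of fixed length with endpoint $y_0$. By \eqref{Mn}, $m\le C\|F\|_{L^2(M_n)}$. The Phragm\'en--Lindel\"of principle gives
\begin{equation}\label{growth}
|F(z)|\le C\|F\|_{L^2(M_n)}\jb z^Be^{\pi|\im z|}.
\end{equation}

For $b>0$, let $\mathcal B_b$ be the space of entire functions of exponential type at most $b$ which are polynomially bounded on $\R$ and belong to $L^2(M)$. A function $F\in\mathcal B_b$ is the limit in $L^2(M)$ of the Schwartz functions $F(z)\chi(\epsilon z)$. Applying the previous argument to them gives \eqref{growth} for $F$, with $M$ and $b$ in place of $M_n$ and $\pi$. Thus $\mathcal B_b$ is closed and has a reproducing kernel $K^b$. The same approximation shows that $\mathcal B$ is the closure of $\bigcup_{b<\pi}\mathcal B_b$.

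For each rational $x$, the function $b\mapsto K^b(x,x)$ is nondecreasing. Outside a countable set of values of $b$, all these functions are continuous, and then $\bigcup_{b'<b}\mathcal B_{b'}$ is dense in $\mathcal B_b$. By scale invariance, the probability of this density does not depend on $b$. By Fubini's theorem, it equals one. Hence $\mathcal B=\mathcal B_\pi$ almost surely, and we write $K=K^\pi$.

\medskip\noindent\emph{Convergence of the kernels.} For $F\in\mathcal S$, the periodization $F_n(y)=\sum_{k\in\mathbb Z}F(y+kn)$ belongs to $\mathcal T_n$. On $[-n/2,n/2]$, it differs from $F$ by $O(n^{-j})$ for all $j$. By \eqref{Mn}, $\|F_n\|_{L^2(M_n)}\to\|F\|_{L^2(M)}$. Since $K(x,x)$ is the supremum of $|F(x)|^2/\|F\|^2$ over $\mathcal S$, we obtain
$$\liminf_n K_n(x,x)\ge K(x,x)>0.$$
By \eqref{growth}, the kernels $K_n$ form a normal family. Let $k$ be a limit point of $K_n(\cdot,x)$. Then $k\in\mathcal B_\pi$, $k(x)\ge K(x,x)$, and $\|k\|^2\le k(x)$ by Fatou's lemma. Therefore
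$$\|k-K(\cdot,x)\|^2=\|k\|^2-2k(x)+K(x,x)\le0.$$
Thus $K_n\to K$ locally uniformly, almost surely.

By Hurwitz's theorem, $\Lambda_n(\xi_n)\to\Lambda(\xi)$ whenever $\xi_n\to\xi$. No two nodes merge, because $K(\lambda,\lambda)>0$. By \eqref{quad}, the functions $K(\cdot,\lambda)$, $\lambda\in\Lambda(\xi)$, are orthogonal.

We now apply the second identity of \eqref{quad} to the periodizations of $F\in\mathcal S$ and of $XF$. The total mass of the quadrature is at most $Cn^{2q}$, so the errors $O(n^{-j})$ are negligible. The identity for $XF$ shows that the sum for $F$ has uniformly small tails. In the limit,
$$\|F\|^2=\sum_{\lambda\in\Lambda(\xi)}\frac{|F(\lambda)|^2}{K(\lambda,\lambda)},\qquad F\in\mathcal S.$$
So the $K(\cdot,\lambda)$ form an orthogonal basis of $\mathcal B$. The operator which multiplies $K(\cdot,\lambda)$ by $\lambda$ is self-adjoint. It extends the restriction of $X$ to $\mathcal S$, since $(XF)(\lambda)=\lambda F(\lambda)$.

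\medskip\noindent\emph{Law of the spectrum.} For an independent uniform $\eta$, the nodes form a circular $\beta$-ensemble scaled to intensity one. They converge in law to $\mathrm{Sine}_\beta$ \cite{KS09,Nak14}. Let $\xi_n$ be the first nonnegative node. Along a subsequence, $(M,K,\xi_n)$ converges in law to some $(M,K,\xi)$, and $\Lambda(\xi)$ is then a $\mathrm{Sine}_\beta$ process.

Finally, consider the reproducing kernel at $1$ of the polynomials of degree less than $n$ in $L^2(\mu)$. It is orthogonal to
$$(\zeta-1)\zeta^{k-1}=-\frac{\zeta^k}{\zeta-1}\,|1-\zeta|^2,\qquad1\le k\le n-1.$$
It thus solves \eqref{orth} with $d=1$ and with $n-1$ in place of $n$. By \eqref{circjac} and the rotation invariance of $\mu$, the set $\Lambda_n(0)$ has the Palm distribution of the scaled circular ensemble (compare \cite{VV23}). These ensembles and their limit are stationary with the same intensity, so the Palm distributions converge. This gives the law of $\Lambda(0)$. \qed

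\section{Proof of Theorem \ref{airy}}

Let $\mathcal H_n\subset L^2(M(du))$ be the space of the functions
$$F(u)=P(x)e^{-x^2/4},\qquad x=2\sqrt n+n^{-1/6}u,\qquad\deg P<n.$$
Let $\lambda_1^n\ge\lambda_2^n\ge\cdots$ be the eigenvalues of the compression of $X$ to $\mathcal H_n$. By Theorem \ref{finite} and Proposition \ref{bounds}(i), they have the law of the points $n^{1/6}(x_j-2\sqrt n)$, where $(x_j)$ is the $\beta$-ensemble of weight $e^{-\beta x^2/4}$. By \cite[Theorem 1.1]{RRV11}, they converge jointly in law to $\mathrm{Airy}_\beta$.

For $\tau\in\R$, let $\mathcal D_\tau$ be the space of the $F_g$ with $g$ smooth and compactly supported in $(\tau,\infty)$. Let
$$\lambda_k(\tau)=\sup_{V\subset\mathcal D_\tau,\ \dim V=k}\ \inf_{F\in V\setminus\{0\}}\frac{\int u|F|^2dM}{\int|F|^2dM}.$$
We will prove that almost surely $\sup_n\lambda_1^n<\infty$, and that for all $k$ and all $\epsilon>0$,
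\begin{equation}\label{sandwich}
\lambda_k(0)\le\liminf_n\lambda_k^n\le\limsup_n\lambda_k^n\le\lambda_k(-\epsilon).
\end{equation}
This is enough. Indeed, $\lambda_k(-\epsilon)$ is nondecreasing in $\epsilon$, and by translation invariance it has the law of $\lambda_k(0)+\epsilon$. Hence it tends almost surely to $\lambda_k(0)$ as $\epsilon\to0$, and $\lambda_k^n\to\lambda_k(0)$. The numbers $\lambda_k(0)$ therefore form an $\mathrm{Airy}_\beta$ process, and in particular they tend to $-\infty$. By the max-min principle, they are the spectrum of the Friedrichs extension.

\medskip\noindent\emph{The lower bound.} Let $h_k$ be the Hermite functions, orthonormal in $L^2(dx)$, with Gaussian factor $e^{-x^2/4}$. They satisfy
$$xh_k=\sqrt{k+1}\,h_{k+1}+\sqrt k\,h_{k-1},\qquad2h_k'=\sqrt k\,h_{k-1}-\sqrt{k+1}\,h_{k+1}.$$
Moreover, $k^{1/12}h_k(2\sqrt k+k^{-1/6}u)\to\Ai(u)$ locally uniformly \cite[Theorem 8.22.9]{Sze75}. For $g$ smooth and compactly supported in $(0,\infty)$, and for $n$ large, let
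$$F_n(u)=n^{-1/4}\sum_{j\ge1}c_j\,h_{n-j}(2\sqrt n+n^{-1/6}u),\qquad c_j=g(jn^{-1/3}).$$
Then $F_n\in\mathcal H_n$, $F_n\to F_g$ locally uniformly, and $\int|F_n|^2du=n^{-1/3}\sum_j|c_j|^2$ is bounded. Multiplication by $u$ and differentiation in $u$ replace $c_j$, respectively, by
\begin{gather*}
n^{1/6}\big(\sqrt{n-j}\,c_{j+1}+\sqrt{n-j+1}\,c_{j-1}-2\sqrt n\,c_j\big),\\
\tfrac12n^{-1/6}\big(\sqrt{n-j+1}\,c_{j-1}-\sqrt{n-j}\,c_{j+1}\big).
\end{gather*}
These are again samples at $jn^{-1/3}$ of functions which are bounded in $C^\infty$ and supported in a fixed compact set. (They approximate $g''-tg$ and $-g'$.) By iteration, $u^iF_n$ and its derivative are bounded in $L^2(du)$ for every $i$. Hence $|F_n(u)|\le C_i\jb u^{-i}$, and $F_n\to F_g$ in $L^2(\jb uM)$. The max-min principle gives the first inequality in \eqref{sandwich}.

\medskip\noindent\emph{A growth bound in $\mathcal H_n$.} We use the maximum principle for weighted polynomials, as in \cite{ST97}. Let $L=4n^{2/3}$ and
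$$\phi_n(z)=\re\int_0^z\sqrt{v(1+v/L)}\,dv,$$
where the root is analytic off $[-L,0]$ and positive for $v>0$. The function $\phi_n$ is continuous, harmonic off $[-L,0]$, and zero on $[-L,0]$. At infinity, it equals $\re(x^2)/4-n\log|x|+O(1)$, where $x=2\sqrt n+n^{-1/6}z$.

Write $z=\frac L4(v+v^{-1}-2)$ with $|v|\ge1$, and let $\Omega(z)=1+\sqrt L(1-v^{-1})$. Then
$$1+4|z|/|v|\le|\Omega(z)|^2\le C\jb z.$$
Let $F\in\mathcal H_n$, let $B=A$, and let $m=\sup_{[-L,0]}|F|/\jb u^B$. The function $\log|F|+\phi_n-2B\log|\Omega|$ is subharmonic off $[-L,0]$ and bounded above at infinity. By the maximum principle,
$$|F(z)|\le Cm\jb z^Be^{-\phi_n(z)}.$$
Let $u_0\in[-L,0]$ be a point where $m$ is attained. The function $\phi_n$ is bounded on the disc of center $u_0$ and radius $\jb{u_0}^{-1/2}$. By Cauchy's estimate, $|F|\ge m\jb{u_0}^B/2$ on an interval of length $\jb{u_0}^{-1/2}/C$ containing $u_0$. Proposition \ref{bounds}(iii) then gives $m\le C\|F\|_{L^2(M)}$. Thus, uniformly in $n$,
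\begin{equation}\label{growthA}
|F(z)|\le C\|F\|_{L^2(M)}\jb z^Be^{-\phi_n(z)}.
\end{equation}
We have $\phi_n(u)\ge\frac23u^{3/2}$ for $u\ge0$, so \eqref{growthA} shows that $\sup_n\lambda_1^n<\infty$. Also, $\phi_n(z)\to\frac23\re z^{3/2}$ locally uniformly, with the principal branch.

\medskip\noindent\emph{The upper bound.} Take a subsequence along which $\lambda_k^n$ tends to its upper limit $\lambda$, which is finite. The first $k$ unit eigenvectors satisfy $\int u|F|^2dM\ge-C$. Together with \eqref{growthA} on the positive axis, this gives $\int|u||F|^2dM\le C$. Along a further subsequence, they therefore converge locally uniformly and in $L^2(M)$ to an orthonormal family. Let $V$ be its span. Every $F\in V$ is entire and satisfies
$$|F(z)|\le C\jb z^Be^{-\frac23\re z^{3/2}},\qquad\int u|F|^2dM\ge\lambda\int|F|^2dM.$$
The last inequality follows from dominated convergence on the positive axis and Fatou's lemma on the negative axis. It remains to approximate each $F\in V$ by elements of $\mathcal D_{-\epsilon}$ in $L^2(\jb uM)$.

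For $0<\delta<\epsilon$, the function $F_\delta(z)=F(z)\chi(\delta\sqrt{-z})$ is entire, because $\chi$ is even. It tends to $F$ in $L^2(\jb uM)$ as $\delta\to0$. For every $j$,
\begin{equation}\label{Fdelta}
|F_\delta(z)|\le C_{j,\delta}\jb z^{-j}\exp\big(-\tfrac23\re z^{3/2}+\delta\re\sqrt z\big).
\end{equation}
By Cauchy's estimates, $F_\delta$ is a Schwartz function on $\R$. The map $g\mapsto F_g$ is a continuous involution of the Schwartz space, since the Fourier transform of $\Ai$ is $e^{i\xi^3/3}$. Hence $F_\delta=F_g$ for the Schwartz function
$$g(t)=\int F_\delta(u)\Ai(u+t)\,du.$$

We claim that $g(t)=0$ for $t\le-\delta$. With $\mathsf j=e^{2i\pi/3}$, we have $\Ai(z)=-\mathsf j\Ai(\mathsf jz)-\bar{\mathsf j}\Ai(\bar{\mathsf j}z)$. In the closed upper half-plane, the asymptotics of the Airy function give
$$|\Ai(\bar{\mathsf j}(z+t))|\le C_t\exp\big(\tfrac23\re z^{3/2}+t\re\sqrt z\big).$$
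By \eqref{Fdelta}, the entire function $F_\delta(z)\Ai(\bar{\mathsf j}(z+t))$ is $O(\jb z^{-2})$ there when $t\le-\delta$. Its integral over $\R$ thus vanishes. The other term is treated in the same way in the lower half-plane, and the claim follows.

The function $g$ is therefore a limit, in the Schwartz space, of smooth functions with compact support in $(-\epsilon,\infty)$. Since $M$ has polynomial growth, $F_\delta$ is a limit of elements of $\mathcal D_{-\epsilon}$ in $L^2(\jb uM)$. Hence $\lambda_k(-\epsilon)\ge\lambda$, which completes the proof of \eqref{sandwich} and of Theorem \ref{airy}. \qed

\end{document}
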